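\documentclass{article}
\title{Soft thresholding with a hard readout:\\ the exact sparsity cost of restricted optimality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amsfonts,amssymb,natbib}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ftwo}{\mathbb{F}_2}
\newcommand{\loss}{\mathsf{f}}
\newcommand{\reg}{\mathsf{R}}
\newcommand{\Pen}{\mathsf{P}}
\newcommand{\Fs}{\mathsf{F}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Qs}{\mathsf{Q}}
\newcommand{\Ms}{\mathsf{M}}
\newcommand{\Run}{\mathsf{Run}}
\newcommand{\thr}{\Psi_s}
\newcommand{\HT}{\thr^{\textnormal{HT}}}
\newcommand{\ST}{\thr^{\textnormal{ST}}}
\newcommand{\FT}{\thr^{\textnormal{FT}}}
\newcommand{\hx}{\widehat{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
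\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prox}{Prox}

\begin{document}
\maketitle

\begin{abstract}
An algorithm achieves restricted optimality if its $s$-sparse output is as good as every $s'$-sparse vector. For objectives with restricted condition number $\kappa$, Liu and Barber showed that iterative thresholding can achieve this when $s>(2\kappa-1)s'$, and that no thresholding operator improves on that ratio. We show that the threshold for efficient algorithms in general is $s=\kappa s'$. It is attained by iterating soft thresholding, which has no such guarantee on its own, and reporting a hard thresholded point in place of the iterate. An accelerated method reaches accuracy $\eps$ in $O(\sqrt\kappa\log(1/\eps))$ gradient evaluations whenever $s\geq\kappa s'$, with no additional assumption on the objective. Conversely, if $s<\kappa s'$ then no algorithm succeeds with a dimension-free number of evaluations. For least squares, we prove that sparsity $(1-\gamma)\kappa s'$ is NP-hard to attain for every fixed $\kappa>1$ and $\gamma>0$. This gives the sharp form of a conjecture of Axiotis and Sviridenko, previously known only under the Small-Set Expansion Hypothesis and without the constant. The same threshold holds for rank constraints.
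\end{abstract}

\section{Introduction}

Given a differentiable function $\loss:\R^d\to\R$ and a sparsity level $s'\geq1$, we are interested in the problem
\[\loss^*=\min_{\norm{y}_0\leq s'}\loss(y),\]
and in its analogue for matrices of rank at most $s'$. Since this is NP-hard even for least squares \citep{natarajan1995}, it is common to allow the algorithm a larger budget $s\geq s'$, and to ask for a vector $\hx$ with
\begin{equation}\label{eqn:RO}
\norm{\hx}_0\leq s\quad\text{and}\quad\loss(\hx)\leq\loss^*+\eps .
\end{equation}
Following \citet{liu2020}, we call this {\em restricted optimality}. How large does $s/s'$ need to be for \eqref{eqn:RO} to be tractable at every accuracy $\eps$?

The answer depends on the restricted condition number $\kappa$ of $\loss$. Iterative hard thresholding needs $s/s'$ of order $\kappa^2$. \citet{liu2020} proved that certain operators between hard and soft thresholding need only $s/s'>2\kappa-1$, and that this is best possible among thresholding operators. To our knowledge, no smaller ratio has been established since for any efficient method.

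In this work we show that the right ratio is $\kappa$. The lower bound of \citet{liu2020} applies to methods that report their own iterates. We separate the point that is carried forward from the point that is reported:
\begin{equation}\label{eqn:iter}
\begin{cases}
\text{Gradient step: } z_t=x_{t-1}-\eta_t\nabla\loss(x_{t-1}),\\
\text{Sparsity step: } x_t=\thr(z_t),\\
\text{Readout step: } \hx_t=\HT(z_t).
\end{cases}
\end{equation}
Here $\thr$ is an $s$-sparse thresholding operator and $\HT$ is hard thresholding. The readout needs no extra gradient and does not affect later iterates. With it, soft thresholding achieves restricted optimality as soon as $s\geq\kappa s'$ (Theorem~\ref{thm:soft}). Firm thresholding does so at a linear rate, even when $s=\kappa s'$ (Theorem~\ref{thm:firm}), and an accelerated method reduces the iteration count from order $\kappa$ to order $\sqrt\kappa$ (Theorem~\ref{thm:accel}).

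We then prove that the ratio $\kappa$ cannot be lowered by any kind of algorithm. This holds unconditionally when $\loss$ is accessed through its values and gradients (Theorem~\ref{thm:query}). For an explicitly given least squares objective, it holds unless $\mathrm{P}=\mathrm{NP}$ (Theorem~\ref{thm:NP}). All proofs are in the appendix.

\section{Background: sparse minimization}

\subsection{Restricted strong convexity and restricted smoothness}
We write $\norm{\cdot}$ for the Euclidean or Frobenius norm, and take $s'\leq s<d$. As in \citet{liu2020}, we say that $\loss$ satisfies $(\alpha,s)$-RSC and $(\beta,s)$-RSM if
\begin{equation}\label{eqn:RSC}
\frac\alpha2\norm{y-x}^2\leq\loss(y)-\loss(x)-\inner{\nabla\loss(x)}{y-x}\leq\frac\beta2\norm{y-x}^2\quad\text{for all $s$-sparse $x,y$.}
\end{equation}
Nothing is assumed about $\loss$ at denser points. We set $\kappa=\beta/\alpha$ and assume $\kappa>1$. (If $\kappa=1$, the first readout with $\eta_1=1/\beta$ is already a global $s$-sparse minimizer.)

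\subsection{Iterative thresholding}
For $z\in\R^d$, let $S$ index the $s$ entries of largest magnitude, with ties broken by a fixed rule, and let $\theta=\max_{i\notin S}|z_i|$. Hard and soft thresholding at level $s$ are
\[\big(\HT(z)\big)_i=z_i\cdot\one\{i\in S\},\qquad\big(\ST(z)\big)_i=\sign(z_i)\cdot(|z_i|-\theta)_+ .\]
\citet{liu2020} attach to each operator $\thr$ its {\em relative concavity} $\gamma_{s,\rho}(\thr)$, where $\rho=s'/s$. Their main theorem says that, if $\gamma_{s,\rho}(\thr)<\frac1{2\kappa}$ and $\eta_t=1/\beta$, then every $s'$-sparse $y$ satisfies
\begin{equation}\label{eqn:LB}
\min_{t\leq T}\loss(x_t)\leq\loss(y)+\left(\frac{1-1/\kappa}{1-2\gamma_{s,\rho}(\thr)}\right)^T\cdot\frac\beta2\norm{x_0-y}^2 .
\end{equation}
They also show that the iterates can stall above $\loss^*$ if $\gamma_{s,\rho}(\thr)>\frac1{2\kappa}$, and that the smallest possible relative concavity is $\frac{\rho}{1+\rho}$. This is the source of the ratio $2\kappa-1$. Every continuous operator, including $\ST$, has relative concavity at least $1$.

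\subsection{Related literature}

\paragraph{Restricted optimality}
\citet{jain2014} proved \eqref{eqn:RO} for iterative hard thresholding with $s/s'=O(\kappa^2)$. Adaptive regularization \citep{axiotis2021,axiotis2022} gives $s/s'=O(\kappa)$, with constants larger than that of \citet{liu2020}. The faster of these two methods takes $O(\kappa\log(1/\eps))$ iterations. The earlier one measures smoothness only along very sparse directions, so its condition number can be smaller than ours. Hard thresholding with momentum is studied by \citet{khanna2018}. We are not aware of an earlier proof of \eqref{eqn:RO} under \eqref{eqn:RSC} with $s=O(\kappa s')$ and an iteration count of order $\sqrt\kappa$.

\paragraph{Penalized and homotopy methods}
Our algorithms are built from familiar parts. Undoing the shrinkage of an $\ell_1$ solution is the idea behind the relaxed Lasso \citep{meinshausen2007}. Firm thresholding is due to \citet{gao1997}, and is the proximal map of the MCP penalty of \citet{zhang2010}. Our inner loop is an accelerated proximal gradient method with two proximal steps per iteration, in the style of \citet{nesterov2013}. Lowering a penalty gradually, so that the iterates stay sparse, was analyzed for the Lasso by \citet{xiao2013} and accelerated by \citet{lin2015}. Those works aim at the penalized solution, and do not compare with $\loss^*$.

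\paragraph{Computational lower bounds}
\citet{foster2015} proved bicriteria hardness for sparse regression without tracking the condition number. \citet[Conjecture 27]{axiotis2021} conjectured that no polynomial-time algorithm attains $s=O(\kappa^{1-a}s')$, for any $a>0$. \citet{lin2026} recently proved this assuming the Small-Set Expansion Hypothesis. We compare their result with ours in Section~\ref{sec:regression}.

\section{Convergence of iterative thresholding with a readout}\label{sec:upper}

\subsection{Soft thresholding}

\paragraph{Stationary points}
To see where the ratio $\kappa$ comes from, let $x$ be a fixed point of \eqref{eqn:iter} with $\thr=\ST$ and $\eta_t=1/\beta$, and let $\tau=\beta\theta$. The entries of $\nabla\loss(x)$ are at most $\tau$ in magnitude, with equality on $S$, and $x_i\nabla_i\loss(x)\leq0$ for all $i$. Applying the two sides of \eqref{eqn:RSC} to an $s'$-sparse $y$ and to the readout $\hx$ gives
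\[\loss(y)\geq\loss(x)-\frac{s'\tau^2}{2\alpha},\qquad\loss(\hx)\leq\loss(x)-\frac{s\tau^2}{2\beta}.\]
Thus $x$ may be worse than $y$, but when $s\geq\kappa s'$ the readout makes up the difference.

\paragraph{Convergence results}
We allow any step sizes $\eta_t\geq1/\beta$ for which
\begin{equation}\label{eqn:step}
\loss(\hx_t)\leq\loss(x_{t-1})+\inner{\nabla\loss(x_{t-1})}{\hx_t-x_{t-1}}+\frac1{2\eta_t}\norm{\hx_t-x_{t-1}}^2 .
\end{equation}
The fixed choice $\eta_t=1/\beta$ always qualifies.

\begin{theorem}\label{thm:soft}
Assume \eqref{eqn:RSC} and $s\geq\kappa s'$, and let $\rho=s'/s$. Run \eqref{eqn:iter} with $\thr=\ST$ from an $s$-sparse $x_0$, using step sizes as above. Then for all $s'$-sparse $y$ and all $T\geq1$,
\[\min_{t\leq T}\loss(\hx_t)\leq\loss(y)+\min\left\{\left(\frac{1-1/\kappa}{1-\rho}\right)^T,\ \frac1T\right\}\cdot\frac\beta2\norm{x_0-y}^2 .\]
\end{theorem}
\noindent In other words, \eqref{eqn:LB} holds with $\rho/2$ in place of the relative concavity. Since $\frac\rho2<\frac\rho{1+\rho}$, both the range of $\rho$ and the rate are better than what \eqref{eqn:LB} gives for any operator.

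\subsection{Firm thresholding and the boundary case}
The linear rate in Theorem~\ref{thm:soft} disappears as $s$ approaches $\kappa s'$. We can restore it by shrinking large entries less, using the firm thresholding operator
\[\big(\FT(z)\big)_i=\sign(z_i)\cdot\min\left\{|z_i|,\ \frac{(|z_i|-\theta)_+}{1-1/\kappa}\right\}.\]
\begin{theorem}\label{thm:firm}
Assume \eqref{eqn:RSC} and $s\geq\kappa s'$. Run \eqref{eqn:iter} with $\thr=\FT$ and $\eta_t=1/\beta$ from an $s$-sparse $x_0$. Then for all $s'$-sparse $y$ and all $T\geq1$,
\[\min_{t\leq T}\loss(\hx_t)\leq\loss(y)+\frac{\alpha\norm{x_0-y}^2}{\big(1+\frac1{66\kappa}\big)^{T/3}-1}.\]
\end{theorem}
\noindent The proof shows that, until a good readout is found, $\norm{x_t-y}^2$ decreases at a speed proportional to its distance from zero or from one other critical value. Passing that value takes only logarithmically many steps.

\subsection{Acceleration}\label{sec:accel}
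Adding momentum is delicate, because \eqref{eqn:RSC} gives no information at points that are not $s$-sparse. Our approach is to run an accelerated method on a penalized objective and interrupt it when its support overflows. An overflow turns out to force a good readout.

Rescale $\loss$ so that $\alpha=1$ and $\beta=\kappa$, and suppose $\kappa\geq2$. Set
\[K=s/\kappa,\qquad\mu=\tfrac1{16},\qquad c=1-\mu,\qquad M=\kappa-c,\qquad\lambda=\sqrt{\mu/M}.\]
For a penalty level $h>0$, let $\tau=\sqrt{2h}$ and define
\[\phi(a)=\int_0^a(\tau-cr)_+\,dr,\qquad\reg_h(x)=\sum_i\phi(|x_i|),\qquad\Pen_h=\loss+\reg_h .\]
We split $\Pen_h=\Fs+\Bs$, where $\Fs=\loss-\frac c2\norm{\cdot}^2$ and $\Bs=\reg_h+\frac c2\norm{\cdot}^2$. The function $\Bs$ is convex, and its proximal map is
\[\big(\Prox_{t\Bs}(z)\big)_i=\sign(z_i)\cdot\min\big\{(|z_i|-t\tau)_+,\ |z_i|/(1+tc)\big\}.\]

\paragraph{Inner loop}
Given an $s$-sparse $u_0$, the routine $\Run(u_0,h)$ sets $u=v=u_0$ and repeats the following step $n=\lceil19/\lambda\rceil$ times:
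\begin{equation}\label{eqn:inner}
x=\frac{u+\lambda v}{1+\lambda},\quad z=x-\frac{\nabla\Fs(x)}M,\quad u^+=\Prox_{\Bs/M}(z),\quad v^+=\Prox_{\Bs/(\lambda M)}\Big(\frac{z-(1-\lambda)u}\lambda\Big).
\end{equation}
At each step it records the readout $\hx=\HT(x-\nabla\loss(x)/\kappa)$. If $|\supp(u^+)\cup\supp(v^+)|>s$, it halts and reports an {\em overflow}. Otherwise it replaces $(u,v)$ by $(u^+,v^+)$. After $n$ steps it returns $u$.

\paragraph{Outer loop}
Let $\Delta>0$ be an upper bound on $\loss(0)-\loss^*$. Initialize $h=\Delta/K$, $\delta=\frac1{64}$ and $u=\Run(0,h)$, stopping if this call overflows. Each round then calls $\Run(u,(1-\delta)h)$ and proceeds in one of two ways.
\begin{itemize}
\item {\em Descent.} If there is no overflow, replace $u$ by the output, $h$ by $(1-\delta)h$, and $\delta$ by $\min\{1.01\delta,\frac1{64}\}$.
\item {\em Retreat.} If there is an overflow, call $\Run(u,(1+2\delta)h)$, and stop if this also overflows. Otherwise replace $u$ by the output, $h$ by $(1+2\delta)h$, and $\delta$ by $\delta/2$.
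\end{itemize}
The answer at any time is the readout with the lowest value of $\loss$. When $\kappa<2$, we use the method of Theorem~\ref{thm:firm} from $x_0=0$ instead.

\begin{theorem}\label{thm:accel}
Assume \eqref{eqn:RSC} and $s\geq\kappa s'$, and let $\Delta\geq\loss(0)-\loss^*$. For every $\eps\in(0,\Delta]$, this algorithm finds an $s$-sparse $\hx$ with $\loss(\hx)\leq\loss^*+\eps$ within
\[C\sqrt\kappa\,\log(2\Delta/\eps)\]
evaluations of $\loss$ and $\nabla\loss$, where $C$ is a universal constant. All evaluations are at $s$-sparse points.
\end{theorem}
\noindent The algorithm is deterministic and spends $O(d)$ operations per evaluation. By \eqref{eqn:RSC}, one can always take $\Delta=\norm{\Psi^{\textnormal{HT}}_{s'}(\nabla\loss(0))}^2/2\alpha$, which is at most $\kappa(\loss(0)-\loss^*)$. Unconstrained minimization in $s'$ variables is a special case of our problem. So for $\kappa\geq2$ and large $s'$, the order $\sqrt\kappa\log(1/\eps)$ is optimal for deterministic first-order methods \citep{nemirovski1983}.

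\section{A lower bound for all algorithms}\label{sec:lower}
We next show that the condition $s\geq\kappa s'$ is necessary. The algorithm may now be randomized, may query dense points, and may do unlimited computation between queries.

\begin{theorem}\label{thm:query}
Let $s<\kappa s'$. Put $\gamma=1-\frac{s}{\kappa s'}$ and $\delta=\frac\gamma{6\kappa}$, and let $d\geq44s'/\delta^4$. Consider any algorithm that evaluates $(\loss,\nabla\loss)$ at no more than $T$ points and returns an $s$-sparse $\hx$. There is a function $\loss$, which is $\alpha$-strongly convex and $\beta$-smooth on all of $\R^d$, such that
\[\loss(\hx)-\loss^*\geq\frac\gamma2\big(\loss(0)-\loss^*\big)>0\]
with probability at least $1-(T+1)p$, where $p=\big(\frac{44s'}{\delta^4d}\big)^{\lceil\delta^2s'/4\rceil}$.
\end{theorem}
\noindent For fixed $\kappa$ and $\gamma$, success therefore takes $(d/s')^{\Omega(s')}$ evaluations once $d/s'$ is large. Together with Theorem~\ref{thm:accel}, this shows that a dimension-free guarantee exists if and only if $s\geq\kappa s'$. The construction hides one sparse direction of curvature near $\alpha$ in a function whose curvature appears to be near $\beta$. Hiding a random set from an oracle in this way is a standard device in submodular optimization \citep{feige2011}.

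\section{Low-rank matrices}\label{sec:matrix}
For matrices, we replace sparsity by rank in \eqref{eqn:RO} and \eqref{eqn:RSC}, and apply all thresholding operators and penalties to singular values. The inner loop \eqref{eqn:inner} needs one change: we take $v^+=u+(u^+-u)/\lambda$, and declare an overflow when $\rank(u^+)>s$.

\begin{theorem}\label{thm:matrix}
In the low-rank setting:
\begin{enumerate}
\item[(a)] Theorems~\ref{thm:soft} and~\ref{thm:firm} hold as stated.
\item[(b)] Theorem~\ref{thm:accel} holds if \eqref{eqn:RSC} is assumed at rank $2s$. The output has rank at most $s$, and all evaluations are at rank at most $2s$.
\item[(c)] Theorem~\ref{thm:query} holds on $\R^{n\times n}$ for $n\geq64s'/\delta^4$, with $p=s'2^{-\lfloor\delta^2n/32\rfloor}$.
\end{enumerate}
\end{theorem}
\noindent So $\kappa s'$ is the exact threshold for rank as well. Below it, exponentially many evaluations in $n$ are needed, even when $s'=1$.

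\section{Sparse linear regression}\label{sec:regression}
Theorem~\ref{thm:query} uses a non-quadratic function that the algorithm cannot inspect. One might hope to do better for the least squares loss $\loss(x)=\frac12\norm{Xx-b}^2$, where the design $X$ and response $b$ are given explicitly. Our last result shows that the constant cannot be improved there either.

\begin{theorem}\label{thm:NP}
Fix rational numbers $\kappa>1$ and $\gamma\in(0,1)$. Given an integer $s'$ and rational $X,b$ with $I\preceq X^\top X\preceq\kappa I$, it is NP-hard to distinguish the following cases:
\begin{enumerate}
\item[(i)] some $s'$-sparse $y$ has $\loss(y)\leq\loss(0)-(1-\frac\gamma4)\frac{s'}2$;
\item[(ii)] every $x$ with $\norm{x}_0\leq(1-\gamma)\kappa s'$ has $\loss(x)\geq\loss(0)-(1-\frac\gamma2)\frac{s'}2$.
\end{enumerate}
The same holds for least squares over matrices, with rank in place of sparsity.
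\end{theorem}
\noindent Hence no polynomial-time algorithm achieves \eqref{eqn:RO} with $s\leq(1-\gamma)\kappa s'$ and $\eps<\gamma s'/8$, unless $\mathrm{P}=\mathrm{NP}$ (or $\mathrm{NP}\subseteq\mathrm{BPP}$, for randomized algorithms). Taking $\gamma=\frac12$ and $\kappa$ large rules out $s=O(\kappa^{1-a}s')$, which is the conjecture of \citet{axiotis2021}.

\paragraph{Comparison with small-set expansion}
\citet{lin2026} use an objective made of a graph Laplacian, a ridge term and the linear term $-\inner{\one}{x}$. We keep this form but replace the Laplacian by an orthogonal projection. The following lemma then takes the place of the Small-Set Expansion Hypothesis.

\begin{lemma}\label{lem:subspace}
Fix $D\geq1$ and $\zeta>0$. Given an integer $k$ and a rational orthogonal projection matrix $P$, it is NP-hard to distinguish the following cases:
\begin{enumerate}
\item[(i)] $\norm{(I-P)\one_S}^2\leq\zeta k$ for some set $S$ of size $k$;
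\item[(ii)] $\norm{P\one_S}^2\leq\zeta k$ for every set $S$ of size at most $Dk$.
\end{enumerate}
\end{lemma}
\noindent The usual obstacle to such a statement is that subspaces built from local constraints contain sparse vectors of their own. We do not remove these vectors. We arrange for their mass to be spread over many different magnitudes, so that they are nearly orthogonal to every small indicator vector. The reduction starts from the theorem of \citet{hastad2001} and uses the direct sum technique of \citet{chan2016}. Sampling at many scales also appears, for a different problem and with a different mechanism, in \citet{bhattiprolu2026}.

\section{Discussion}
Restricted optimality costs a factor of exactly $\kappa$ in sparsity or rank, and for vectors this factor is compatible with the optimal first-order rate. The gap between $\kappa$ and $2\kappa-1$ is the price of reporting the same point that the algorithm carries forward.

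Several questions remain. Our accelerated guarantee for matrices assumes \eqref{eqn:RSC} at rank $2s$, and we do not know whether rank $s$ suffices. Theorems~\ref{thm:firm} and~\ref{thm:accel} require $\alpha$ and $\beta$ as inputs, and we have not optimized their constants. Theorem~\ref{thm:NP} treats fixed $\kappa$ and $\gamma$, so for least squares it leaves open a saving of lower order in $s$. Finally, our lower bounds are worst-case, and they do not address designs or responses drawn from a statistical model.

\begin{thebibliography}{99}\small
\bibitem[Axiotis and Sviridenko(2021)]{axiotis2021} K.~Axiotis and M.~Sviridenko. Sparse convex optimization via adaptively regularized hard thresholding. {\em JMLR}, 22, 2021. arXiv:2006.14571.
\bibitem[Axiotis and Sviridenko(2022)]{axiotis2022} K.~Axiotis and M.~Sviridenko. Iterative hard thresholding with adaptive regularization: sparser solutions without sacrificing runtime. In {\em ICML}, 2022. arXiv:2204.08274.
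\bibitem[Bhattiprolu(2026)]{bhattiprolu2026} V.~Bhattiprolu. Inapproximability of $\ell_1\to\ell_2$ subspace distortion. arXiv:2611.22531, 2026.
\bibitem[Chan(2016)]{chan2016} S.~O. Chan. Approximation resistance from pairwise-independent subgroups. {\em J. ACM}, 63(3), 2016.
\bibitem[Feige et~al.(2011)]{feige2011} U.~Feige, V.~Mirrokni, and J.~Vondr\'ak. Maximizing non-monotone submodular functions. {\em SIAM J. Comput.}, 40(4), 2011.
\bibitem[Foster et~al.(2015)]{foster2015} D.~Foster, H.~Karloff, and J.~Thaler. Variable selection is hard. In {\em COLT}, 2015.
\bibitem[Gao and Bruce(1997)]{gao1997} H.-Y. Gao and A.~G. Bruce. WaveShrink with firm shrinkage. {\em Statistica Sinica}, 7, 1997.
\bibitem[H{\aa}stad(2001)]{hastad2001} J.~H{\aa}stad. Some optimal inapproximability results. {\em J. ACM}, 48(4), 2001.
\bibitem[Jain et~al.(2014)]{jain2014} P.~Jain, A.~Tewari, and P.~Kar. On iterative hard thresholding methods for high-dimensional M-estimation. In {\em NIPS}, 2014.
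\bibitem[Khanna and Kyrillidis(2018)]{khanna2018} R.~Khanna and A.~Kyrillidis. IHT dies hard: provable accelerated iterative hard thresholding. In {\em AISTATS}, 2018.
\bibitem[Lewis(1995)]{lewis1995} A.~S. Lewis. The convex analysis of unitarily invariant matrix functions. {\em J. Convex Anal.}, 2, 1995.
\bibitem[Lin et~al.(2026)]{lin2026} H.~Lin, V.~Mirrokni, and D.~P. Woodruff. The condition-number barrier in sparse least squares. arXiv:2608.02588, 2026.
\bibitem[Lin and Xiao(2015)]{lin2015} Q.~Lin and L.~Xiao. An adaptive accelerated proximal gradient method and its homotopy continuation for sparse optimization. {\em Comput. Optim. Appl.}, 60, 2015.
\bibitem[Liu and Barber(2018)]{liu2020} H.~Liu and R.~F. Barber. Between hard and soft thresholding: optimal iterative thresholding algorithms. arXiv:1804.08841, 2018.
\bibitem[Meinshausen(2007)]{meinshausen2007} N.~Meinshausen. Relaxed Lasso. {\em Comput. Statist. Data Anal.}, 52, 2007.
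\bibitem[Natarajan(1995)]{natarajan1995} B.~K. Natarajan. Sparse approximate solutions to linear systems. {\em SIAM J. Comput.}, 24(2), 1995.
\bibitem[Nemirovski and Yudin(1983)]{nemirovski1983} A.~Nemirovski and D.~Yudin. {\em Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem[Nesterov(2013)]{nesterov2013} Y.~Nesterov. Gradient methods for minimizing composite functions. {\em Math. Program.}, 140, 2013.
\bibitem[Xiao and Zhang(2013)]{xiao2013} L.~Xiao and T.~Zhang. A proximal-gradient homotopy method for the sparse least-squares problem. {\em SIAM J. Optim.}, 23(2), 2013.
\bibitem[Zhang(2010)]{zhang2010} C.-H. Zhang. Nearly unbiased variable selection under minimax concave penalty. {\em Ann. Statist.}, 38(2), 2010.
\end{thebibliography}

\appendix
\section{Proofs}

\subsection{Proofs for soft and firm thresholding}
Fix an $s'$-sparse $y$ and a set $S'\supseteq\supp(y)$ of size $s'$. Let $E_t=\norm{x_t-y}^2$. Subtracting the lower bound \eqref{eqn:RSC} on $\loss(y)$ from \eqref{eqn:step} and completing the square gives
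\[2\eta_t\big(\loss(\hx_t)-\loss(y)\big)\leq(1-\eta_t\alpha)E_{t-1}+\norm{\hx_t-z_t}^2-\norm{y-z_t}^2 .\]
Since $\eta_t\alpha\geq1/\kappa$, for any $\rho\in(0,1)$ we have
\begin{equation}\label{eqn:onestep}
2\eta_t\big(\loss(\hx_t)-\loss(y)\big)\leq(1-1/\kappa)E_{t-1}-(1-\rho)E_t-G(z_t).
\end{equation}
Here, writing $x=\thr(z)$ and $r=z-x$, and using $\supp(x)\subseteq S$,
\begin{equation}\label{eqn:G}
G(z)=\norm{y-z}^2-\norm{\HT(z)-z}^2-(1-\rho)\norm{y-x}^2=\rho\norm{y-x}^2-2\inner{y-x}{r}+\norm{r_S}^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
For soft thresholding, $|r_i|\leq\theta$ with equality on $S$, and $x_ir_i\geq0$. The indices outside $S'$ therefore contribute nonnegatively to $\rho\norm{y-x}^2-2\inner{y-x}r$, and
\[G(z)\geq s\theta^2+\sum_{i\in S'}\big(\rho(y_i-x_i)^2-2\theta|y_i-x_i|\big)\geq s\theta^2-s'\theta^2/\rho=0 .\]
Let $q=\frac{1-1/\kappa}{1-\rho}\leq1$. Multiplying \eqref{eqn:onestep} by $q^{T-t}$ and summing, we get
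\[\sum_{t=1}^T2\eta_tq^{T-t}\big(\loss(\hx_t)-\loss(y)\big)\leq(1-\rho)q^TE_0 .\]
The weights on the left add up to at least $\frac2\beta\max\{1,Tq^T\}$, which proves the claim.
\end{proof}

For firm thresholding we take $\rho=1/\kappa$, so that $s'\leq\rho s$. Let $m$ be a median of $(|y_i|)_{i\in S'}$. Define $E_i^*=y_i^2\cdot\one\{|y_i|\leq4m\}$ and $E^*=\sum_iE_i^*$.

\begin{lemma}\label{lem:firm}
Let $x=\FT(z)$, $E=\norm{y-x}^2$ and $\tau=\theta/\rho$. Then $G(z)\geq\frac{\rho(1-\rho)}{66}|E-E^*|$ if $\frac m2\leq\tau\leq2m$, and $G(z)\geq\frac{\rho(1-\rho)}{66}E$ otherwise.
\end{lemma}
\begin{proof}
Let $\xi=r/\rho$. For $i\in S$ we have $\xi_i=\sign(z_i)(\tau-|x_i|)_+$, while for $i\notin S$ we have $x_i=0$ and $|\xi_i|\leq\tau$. Put
\[E_i=(y_i-x_i)^2,\qquad w_i=\tau^2-(\tau-|x_i|)_+^2,\qquad\sigma_i=E_i-2(y_i-x_i)\xi_i+\tau^2\cdot\one\{i\in S'\},\]
and $\sigma=\sum_i\sigma_i$. Since $\norm{\xi_S}^2=s\tau^2-\sum_iw_i$ and $\rho s\geq s'$, \eqref{eqn:G} gives $G/\rho\geq\sigma-\rho\sum_iw_i$. There are three types of index.
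\begin{enumerate}
\item If $i\notin S'$, then $\sigma_i=x_i^2+2x_i\xi_i\geq\max\{E_i,w_i\}$.
\item If $i\in S'$ and $|x_i|\geq\tau$, then $\sigma_i=E_i+\tau^2$.
\item If $i\in S'$ and $|x_i|<\tau$, then $|x_i+\xi_i|\leq\tau$ and $x_i^2+2x_i\xi_i=w_i\geq\tau|x_i|$. Hence $\sigma_i\geq(|y_i|-\tau)^2+w_i$.
\end{enumerate}
In each case $\sigma_i\geq w_i$, so $G\geq\rho(1-\rho)\sigma$.

Suppose $\tau\notin[\frac m2,2m]$. At least half of the indices in $S'$ then have $\big||y_i|-\tau\big|\geq\tau/2$, and hence $\sigma_i\geq\tau^2/4$. Thus $s'\tau^2\leq8\sigma$. For type 3 we have $E_i\leq(|y_i|+\tau)^2\leq2\sigma_i+8\tau^2$, and otherwise $E_i\leq\sigma_i$. So $E\leq2\sigma+8s'\tau^2\leq66\sigma$.

Now suppose $\tau\in[\frac m2,2m]$, so that $2\tau\leq4m\leq8\tau$. We check that $|E_i-E_i^*|\leq64\sigma_i$ for every $i$. This is immediate for type 1, and for type 2 it follows from $E_i^*\leq64\tau^2$. For type 3 with $|y_i|\leq4m$, we have $|E_i-y_i^2|\leq|x_i|(2|y_i|+|x_i|)\leq17\tau|x_i|$. For type 3 with $|y_i|>4m$, we have $E_i^*=0$ and $E_i\leq(|y_i|+\tau)^2\leq9(|y_i|-\tau)^2$. Summing over $i$ completes the proof.
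\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:firm}]
Let $\eps=\min_{t\leq T}\loss(\hx_t)-\loss(y)$, which we may assume is positive. Put $\eps'=2\eps/(\beta-\alpha)$ and $a=\rho/66$. By \eqref{eqn:onestep} and Lemma~\ref{lem:firm},
\[E_{t-1}-E_t\geq g(E_t),\quad\text{where }g(E)=\eps'+a\min\{E,|E-E^*|\}.\]
Since $g$ is $a$-Lipschitz,
\[\int_{E_t}^{E_{t-1}}\frac{dE}{g(E)}\geq\int_0^{g(E_t)}\frac{du}{g(E_t)+au}=\frac{\log(1+a)}a .\]
On the other hand,
\[\int_0^{E_0}\frac{dE}{g(E)}\leq\int_0^{E_0}\frac{dE}{\eps'+aE}+\int_0^{E_0}\frac{dE}{\eps'+a|E-E^*|}\leq\frac3a\log\Big(1+\frac{aE_0}{\eps'}\Big).\]
Summing over $t$ yields $(1+a)^{T/3}\leq1+aE_0/\eps'$. The result follows because $a(\beta-\alpha)/2\leq\alpha$.
\end{proof}

\subsection{Proofs for the accelerated method}
Let $y$ be an $s'$-sparse vector with $\loss(y)=\loss^*$. We use the notation of Section~\ref{sec:accel}, so that $\alpha=1$ and $s'\leq K$. The function $\Fs$ satisfies \eqref{eqn:RSC} with constants $\mu$ and $M$. We first analyze a single call to the inner loop.

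\begin{lemma}\label{lem:run}
Let $\kappa\geq2$, and let $u_0$ be $s$-sparse.
\begin{enumerate}
\item[(a)] If $\Run(u_0,h)$ overflows, then there is an $s$-sparse $u'$ with $\Pen_h(u')\leq\Pen_h(u_0)$ such that the last readout satisfies
\[\loss(\hx)\leq\Pen_h(u_0)-Kh-\tfrac12\reg_h(u').\]
\item[(b)] Otherwise, let $u$ be the output and put $e=3\cdot10^{-8}\,(\Pen_h(u_0)-\Pen_h(u))$. Then $e\geq0$, every $s$-sparse $w$ has $\Pen_h(w)\geq\Pen_h(u)-e$, and
\[\Pen_h(u)-Kh-\loss(y)\leq\mu\reg_h(u)+e+2\sqrt{\mu Khe}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the subscript $h$. Consider one step of \eqref{eqn:inner}. The points $u,v,x$ are $s$-sparse because no overflow has occurred so far. Define
\begin{align*}
\Qs(w)&=\Fs(x)+\inner{\nabla\Fs(x)}{w-x}+\tfrac M2\norm{w-x}^2=\Qs(z)+\tfrac M2\norm{w-z}^2,\\
\Ms(w)&=\Qs\big((1-\lambda)u+\lambda w\big)+(1-\lambda)\Bs(u)+\lambda\Bs(w).
\end{align*}
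Then $u^+$ minimizes the $M$-strongly convex function $\Qs+\Bs$, and $v^+$ minimizes the $\mu$-strongly convex function $\Ms$. We have the identity
\[(1-\lambda)u+\lambda w-x=\lambda\big[(1-\lambda)(w-v)+\lambda(w-x)\big].\]
Combining it with convexity of $\norm{\cdot}^2$, with $M\lambda^2=\mu$, and with restricted strong convexity of $\Fs$, we find that for $s$-sparse $w$,
\begin{equation}\label{eqn:Mupper}
\Ms(w)\leq(1-\lambda)\Big[\Pen(u)+\frac\mu2\norm{w-v}^2\Big]+\lambda\Pen(w).
\end{equation}
If the step does not overflow, then $\Fs(u^+)\leq\Qs(u^+)$. With $\bar u=(1-\lambda)u+\lambda v^+$ we also have $(\Qs+\Bs)(\bar u)\leq\Ms(v^+)$. Hence, for all $w$,
\begin{equation}\label{eqn:Mlower}
\Pen(u^+)+\frac M2\norm{u^+-\bar u}^2+\frac\mu2\norm{w-v^+}^2\leq\Ms(w).
\end{equation}
Since $u^+-v^+=(u^+-\bar u)+(1-\lambda)(u-v^+)$, we have $\norm{u^+-v^+}^2\leq\frac1\lambda\norm{u^+-\bar u}^2+\norm{u-v^+}^2$. As $\mu/\lambda\leq M$, taking $w=u$ in \eqref{eqn:Mupper} and \eqref{eqn:Mlower} shows that $\Pen(u)+\frac\mu2\norm{u-v}^2$ never increases. It starts at $\Pen(u_0)$. So at every step, including one that overflows, \eqref{eqn:Mupper} gives
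\begin{equation}\label{eqn:energy}
\Qs(u)+\Bs(u)=\Ms(u)\leq\Pen(u_0).
\end{equation}

{\em Part (a).} Consider the step that overflows, and let
\[A=\supp(u),\qquad J=\supp(u^+)=\{i:|z_i|>\tau/M\},\qquad I=\supp(v^+)\setminus J .\]
For $i\in I$ we have $|z_i|\leq\tau/M<|z_i-(1-\lambda)u_i|$. This forces $i\in A$ and, by convexity, $|z_i-u_i|>\tau/M$. Write $(\Qs+\Bs)(w)=\Qs(z)+\sum_iq_i(w_i)$, where $q_i(a)=\frac M2(a-z_i)^2+\phi(|a|)+\frac c2a^2$. Define
\[g_i=q_i(0)-q_i(u_i^+)\ \text{ for $i\notin I$},\qquad g_i=q_i(0)-\frac{\tau^2}{2M}\ \text{ for $i\in I$}.\]
Then $g_i\geq0$ on $J$, $g_i\leq0$ on $I$, and $g_i=0$ elsewhere. Moreover $q_i(u_i)\geq q_i(0)-g_i$ for all $i\in A$.

We now choose $S\subseteq I\cup J$ of size $s$. If $|J|\geq s$, take the $s$ indices of $J$ with the largest $g_i$. Otherwise, take any such set containing $J$. Because $I\subseteq A$ and $|A|\leq s$, in both cases $\sum_Sg_i\geq\sum_Ag_i$. Together with \eqref{eqn:energy}, this gives
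\begin{equation}\label{eqn:gains}
\Qs(0)-\sum_{i\in S}g_i\leq\Pen(u_0).
\end{equation}
Let $u'$ be the restriction of $u^+$ to $S$. Then $\Pen(u')\leq(\Qs+\Bs)(u')=\Qs(0)-\sum_{S\cap J}g_i\leq\Pen(u_0)$.

Next let $p=x-\nabla\loss(x)/\kappa=Mz/\kappa$. Then $\Qs(w)+\frac c2\norm w^2=\Qs(0)+\frac\kappa2(\norm{w-p}^2-\norm p^2)$, and this bounds $\loss(w)$ from above when $w$ is $s$-sparse. Since $\hx=\HT(p)$, we get
\[\loss(\hx)\leq\Qs(0)-\frac\kappa2\sum_{i\in S}p_i^2 .\]
For $i\in I$, using $M|z_i|\leq\tau$ and $M\leq\kappa$,
\[\frac\kappa2p_i^2-g_i=\frac{(Mz_i)^2}{2\kappa}+\frac{\tau^2-(Mz_i)^2}{2M}\geq\frac{\tau^2}{2\kappa}.\]
For $i\in J$, optimality of $u_i^+$ gives $\kappa|u_i^+-p_i|=\phi'(|u_i^+|)$. Since $(\phi')^2=\tau^2-2c\phi$,
\[\frac\kappa2p_i^2-g_i=\frac\kappa2(u_i^+-p_i)^2+\phi(|u_i^+|)=\frac{\tau^2}{2\kappa}+\Big(1-\frac c\kappa\Big)\phi(|u_i^+|).\]
Sum over $S$ and apply \eqref{eqn:gains}. Since $s\tau^2/2\kappa=Kh$ and $c/\kappa\leq\frac12$, this proves (a).

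{\em Part (b).} Let $(u,v)$ be the final pair, $\zeta=(1-\lambda)^n\leq10^{-8}$, and $D=\Pen(u_0)-\Pen(u)$. Iterating \eqref{eqn:Mupper} and \eqref{eqn:Mlower} gives, for $s$-sparse $w$,
\[\Pen(u)-\Pen(w)+\frac\mu2\norm{w-v}^2\leq\zeta\Big[\Pen(u_0)-\Pen(w)+\frac\mu2\norm{w-u_0}^2\Big].\]
Taking $w=u_0$ shows that $\frac\mu2\norm{u_0-v}^2\leq D$. With $v'=(v-\zeta u_0)/(1-\zeta)$, we have
\[\norm{w-v}^2-\zeta\norm{w-u_0}^2=(1-\zeta)\norm{w-v'}^2-\tfrac\zeta{1-\zeta}\norm{u_0-v}^2 .\]
Therefore, for $s$-sparse $w$,
\begin{equation}\label{eqn:cert}
\Pen(u)-\Pen(w)+\frac\mu2\norm{w-v'}^2\leq\frac{\zeta(2-\zeta)}{(1-\zeta)^2}D\leq e .
\end{equation}
This proves the first two claims, and $w=u$ gives $\norm{u-v'}\leq\sqrt{2e/\mu}$.

For $r\geq0$, the concave function $a\mapsto\phi(a)-\frac\mu2(a-r)^2$ is maximized at $a=\max\{\tau+\mu r,r\}$, where it equals $h+\mu\phi(r)$. So \eqref{eqn:cert} with $w=y$ implies
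\[\loss(y)=\Pen(y)-\reg(y)\geq\Pen(u)-e-\sum_{i\in\supp(y)}\big(h+\mu\phi(|v_i'|)\big).\]
Finally, $|\supp(y)|\leq K$ and $\phi$ is $\tau$-Lipschitz. Hence $\sum_{i\in\supp(y)}\phi(|v'_i|)\leq\reg(u)+\tau\sqrt K\norm{u-v'}$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:accel}]
Optimality of $y$ gives $\inner{\nabla\loss(y)}y=0$, so $\frac\alpha2\norm y^2\leq\loss(0)-\loss(y)\leq\Delta$. The case $\kappa<2$ therefore follows from Theorem~\ref{thm:firm}.

Let $\kappa\geq2$. Suppose that the initial call and the first $m\geq1$ rounds produce only readouts with $\loss(\hx)>\loss(y)+\eps$. We will show that the algorithm does not stop during this time, and that $m=O(\log(2\Delta/\eps))$. This suffices, since a round takes at most $2n=O(\sqrt\kappa)$ steps.

The map $h\mapsto\reg_h(x)$ is increasing and concave, with derivative $N_h(x)=\sum_i\min\{|x_i|/\tau,1/c\}$. Also, $hN_h\leq\reg_h\leq2hN_h$. Consider the state $(u,h,\delta)$ at the start of one of the $m$ rounds. Let $e$ be the quantity in Lemma~\ref{lem:run}(b) for the call that produced $u$, and define
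\[\nu=\frac{N_h(u)}K,\qquad\chi=\frac{\Pen_h(u)-\loss(y)}{Kh}-1 .\]
A superscript $+$ will denote the next state. For $h'<h$ and $s$-sparse $w$, concavity and Lemma~\ref{lem:run}(b) give
\begin{equation}\label{eqn:path}
\Pen_{h'}(w)\geq\Pen_h(u)-e-(h-h')N_{h'}(w),\qquad\Pen_{h'}(u)\leq\Pen_h(u)-(h-h')K\nu .
\end{equation}
The first readout of the round is computed at $x=u$, so it is at least as good as $u$. Hence $\loss(u)>\loss(y)+\eps$. We will prove by induction that
\begin{equation}\label{eqn:inv}
e\leq10^{-3}\,\delta Kh\,(\delta+\nu).
\end{equation}
Given \eqref{eqn:inv}, Lemma~\ref{lem:run}(b) and the bounds $Kh\nu\leq\reg_h(u)\leq2Kh\nu$ imply
\begin{equation}\label{eqn:chi}
\chi\leq\frac{\nu+\delta}6\qquad\text{and}\qquad\eps<\loss(u)-\loss(y)\leq Kh(1+\chi-\nu)\leq2Kh .
\end{equation}

{\em Initialization.} An overflow would give $\loss(\hx)\leq\loss(0)-\Delta\leq\loss(y)$, so there is none. Also $\Pen_h(0)-\Pen_h(u)\leq\loss(0)-\loss(y)\leq Kh$, which implies \eqref{eqn:inv} as $\delta=\frac1{64}$.

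{\em Descents.} Apply \eqref{eqn:path} with $h'=h^+=(1-\delta)h$ and $w=u^+$. The call lowers $\Pen_{h^+}$ by at most
\[e+\delta Kh(\nu^+-\nu)\leq\delta Kh(\delta+\nu^+),\]
so \eqref{eqn:inv} is preserved. The first inequality in \eqref{eqn:path} also gives
\begin{equation}\label{eqn:descent}
(1-\delta)\chi^+\geq\chi+\delta\big(1-\nu^+-10^{-3}(\delta+\nu)\big).
\end{equation}

{\em Retreats.} Let $h'=(1-\delta)h$, and take $u'$ from Lemma~\ref{lem:run}(a). Since $\Pen_{h'}(u')\leq\Pen_{h'}(u)$, \eqref{eqn:path} gives $N_{h'}(u')\geq K\nu-e/(\delta h)$. Hence
\[\eps<\Pen_h(u)-\loss(y)-Kh'-\tfrac12h'N_{h'}(u')\leq Kh\Big(\chi+\frac76\delta-\frac\nu3\Big).\]
Comparing with \eqref{eqn:chi}, we see that a retreat can only start from a state with
\begin{equation}\label{eqn:retreat}
\nu\leq8\delta\leq\tfrac18,\qquad-\tfrac76\delta\leq\chi\leq\tfrac32\delta,\qquad\eps\leq\tfrac43\delta Kh .
\end{equation}
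The second call uses $h^+=(1+2\delta)h$, and $\Pen_{h^+}(u)\leq\Pen_h(u)+2\delta Kh\nu$. Thus
\[\Pen_{h^+}(u)-Kh^+-\loss(y)\leq Kh(\chi+2\delta\nu-2\delta)<0,\]
and by Lemma~\ref{lem:run}(a) this call cannot overflow. Its output satisfies $\Pen_{h^+}(u^+)\geq\Pen_h(u^+)\geq\Pen_h(u)-e$. So the call lowers $\Pen_{h^+}$ by at most $e+2\delta Kh\nu\leq17\delta^2Kh$, which preserves \eqref{eqn:inv}. The same inequality gives $(1+2\delta)\chi^+\geq\chi-2\delta-e/(Kh)\geq-4\delta$, and so $\chi^+\geq-8\delta^+$.

{\em Consecutive retreats.} Number the states between two consecutive retreats as $0,\dots,j$. Thus state $0$ is produced by the first retreat, and the second starts from state $j$. For $i<j$, apply \eqref{eqn:path} at state $i$ with $h'=h_j$ and $w=u_j$. Since $\Pen_{h_j}(u_i)\geq\Pen_{h_j}(u_j)-e_j$, we obtain
\[(h_i-h_j)K(\nu_i-\nu_j)\leq e_i+e_j .\]
Here $h_i-h_j\geq\max\{\delta_ih_i,\delta_jh_j/2\}$ and $\nu_j\leq\frac18$, so \eqref{eqn:inv} implies $\nu_i\leq\frac14$. By \eqref{eqn:descent}, the ratios $\omega_i=\chi_i/\delta_i$ then satisfy
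\[\omega_{i+1}\geq\Big(\omega_i+\frac12\Big)\cdot\frac{\delta_i}{(1-\delta_i)\delta_{i+1}} .\]
The last factor lies in $[\frac1{1.01},\frac{64}{63}]$, so $\omega_{i+1}\geq\min\{\omega_i+\frac14,2\}$ whenever $\omega_i\geq-8$. Since $\omega_0\geq-8$ and $\omega_j\leq\frac32$, we must have $j<40$. As $1.01^{40}<\frac32$, the second retreat starts with a value of $\delta$ that is at most $\frac34$ of that of the first.

{\em Counting rounds.} It follows that the values of $\delta$ at all retreats sum to at most $\frac1{16}$, so $Kh\leq2\Delta$ throughout. By \eqref{eqn:retreat}, every retreat has $\delta\geq3\eps/(8\Delta)$. There are therefore $O(\log(2\Delta/\eps))$ retreats, with fewer than $40$ descents between consecutive ones. After the last retreat, $\delta$ returns to $\frac1{64}$ within $O(\log(2\Delta/\eps))$ descents. From then on, and also before the first retreat, each round multiplies $h$ by $\frac{63}{64}$. Since $\eps/2<Kh\leq2\Delta$, there are $O(\log(2\Delta/\eps))$ such rounds.
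\end{proof}

\subsection{Proof of the lower bound on evaluations}
\begin{proof}[Proof of Theorem~\ref{thm:query}]
Let $a=(\beta-\alpha)/(1+\delta)$ and $b=\alpha+a=\beta-a\delta$. For a set $S'$ of size $s'$, let $u=\one_{S'}/\sqrt{s'}$ and define
\[\loss_0(x)=\frac b2\norm x^2-\inner\one x,\qquad H(x)=\frac12\big(\inner ux-\delta\norm x\big)_+^2,\qquad\loss_u=\loss_0-aH .\]
The function $H$ is continuously differentiable. It vanishes, along with its gradient, outside the open convex cone $\mathcal C=\{x:\inner ux>\delta\norm x\}$. Inside the cone, with $\bar x=x/\norm x$,
\[\nabla^2H(x)=(u-\delta\bar x)(u-\delta\bar x)^\top-\delta\big(\inner u{\bar x}-\delta\big)(I-\bar x\bar x^\top).\]
Since $\norm{u-\delta\bar x}\leq1$ there, this matrix lies between $-\delta I$ and $I$. Integrating along lines shows that $\loss_u$ is $\alpha$-strongly convex and $\beta$-smooth.

Along the ray through $u$, the curvature of $\loss_u$ is $b-a(1-\delta)^2\leq\alpha(1+\gamma/3)$. Hence $\loss_u^*\leq-\frac{s'}{2\alpha(1+\gamma/3)}$. On the other hand, any $s$-sparse $x\notin\mathcal C$ has
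\[\loss_u(x)\geq-\frac s{2b}\geq-\frac{(1-\gamma)s'}{2\alpha(1-\gamma/6)}\geq\Big(1-\frac\gamma2\Big)\loss_u^* .\]
As $\loss_u(0)=0$, it suffices to show that the output is likely to lie outside $\mathcal C$.

Draw $S'$ uniformly at random and fix a unit vector $x$. The set $J=\{i:|x_i|>\delta/(2\sqrt{s'})\}$ has at most $4s'/\delta^2$ elements, and
\begin{equation}\label{eqn:cone}
\inner ux\leq\frac\delta2+\sqrt{|J\cap S'|/s'} .
\end{equation}
So $x\in\mathcal C$ requires $|J\cap S'|\geq j$, where $j=\lceil\delta^2s'/4\rceil$. This has probability at most
\[\binom{|J|}j\Big(\frac{s'}d\Big)^j\leq\Big(\frac{16\mathrm es'}{\delta^4d}\Big)^j\leq p .\]
Now fix the algorithm's random choices and run it on $\loss_0$. Its queries and output do not depend on $S'$, so they all avoid $\mathcal C$ with probability at least $1-(T+1)p$. On this event the algorithm behaves identically on $\loss_u$. Averaging over its random choices gives a fixed $S'$ with the required property.
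\end{proof}

\subsection{Proofs for low-rank matrices}
We use von Neumann's trace inequality, $\inner YZ\leq\inner{\sigma(Y)}{\sigma(Z)}$, where $\sigma(\cdot)$ lists singular values in decreasing order. It implies $\norm{\sigma(Y)-\sigma(Z)}\leq\norm{Y-Z}$. We also use that a convex function invariant under signed permutations lifts to a convex function of the singular values, whose proximal map acts on the singular values \citep{lewis1995}.

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
(a) Inequality \eqref{eqn:onestep} is unchanged, so we only need to extend the lower bounds on $G$. These are $G\geq0$ for soft thresholding, and $G\geq c'E$ or $G\geq\pm c'(E-E^*)$ in Lemma~\ref{lem:firm}, with $c'=\rho(1-\rho)/66$. Fix $Z=U\diag(z)V^\top$ and the singular values of $Y$. This determines $E^*$, as well as which bound is claimed. Each bound then has the form $\inner Y{U\diag(w)V^\top}\leq C'$ for a fixed vector $w$ and number $C'$. By the trace inequality, the left side is largest at some $Y=U\diag(y)V^\top$, with $y$ a signed permutation of $\sigma(Y)$. For such $Y$ the bound is the vector case.

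(b) The outer loop argument is unchanged, so it is enough to check Lemma~\ref{lem:run}. Each query point is a linear combination of two consecutive values of $u$, and so has rank at most $2s$. Thus \eqref{eqn:Mupper} holds. We now have $\bar u=u^+$, and \eqref{eqn:Mlower} follows by comparing $\Qs+\Bs$ at its minimizer $u^+$ and at $(1-\lambda)u+\lambda w$. This gives \eqref{eqn:energy} and \eqref{eqn:cert} as before.

At an overflow, define $q_i$ and $J$ from the singular values of $z$, and take $I=\emptyset$. Then $|J|>s$ and $(\Qs+\Bs)(u)\geq\Qs(z)+\sum_iq_i(\sigma_i(u))$. The proof of part (a) of the lemma applies with $A=\supp(\sigma(u))$. In the last paragraph of the proof of part (b), we replace $y,u,v'$ by their singular values, which can only decrease the distances between them.

(c) In the proof of Theorem~\ref{thm:query}, replace $\inner\one x$ by the trace. Take $u=\Gamma/\sqrt{s'}$, where $\Gamma=\sum_{l\leq s'}w_lw_l^\top$ projects onto a uniformly random $s'$-dimensional subspace, with each $w_l$ uniform on the sphere. Only the probability bound changes.

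Let $X$ be a fixed matrix of unit norm, whose symmetric part has eigenvalues $x_i$ and orthonormal eigenvectors $a_i$. Define $J$ as before, and let $\Pi_J$ project onto the span of $(a_i)_{i\in J}$. The numbers $a_i^\top\Gamma a_i$ lie in $[0,1]$ and sum to $s'$. So \eqref{eqn:cone} holds for $X$ with $\sum_l\norm{\Pi_Jw_l}^2$ in place of $|J\cap S'|$. Thus $X\in\mathcal C$ requires $\norm{\Pi_Jw_l}^2>\delta^2/4$ for some $l$. For $j=\lfloor\delta^2n/32\rfloor$, the moments of the Beta distribution and the bound $|J|\leq\delta^2n/16$ give
\[\E\norm{\Pi_Jw_l}^{2j}=\prod_{i=0}^{j-1}\frac{|J|+2i}{n+2i}\leq\Big(\frac{\delta^2}8\Big)^j .\]
By Markov's inequality and a union bound, $X\in\mathcal C$ has probability at most $s'2^{-j}$.
\end{proof}

\subsection{Proofs for sparse linear regression}
\begin{proof}[Proof of Theorem~\ref{thm:NP}]
Apply Lemma~\ref{lem:subspace} with $D=\kappa$ and $\zeta=\gamma/(4\kappa)$. Set $s'=k$ and
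\[\loss(x)=\frac12\norm{x-\one}^2+\frac{\kappa-1}2\norm{(I-P)x}^2 .\]
Since $\kappa-1$ is a sum of four rational squares, this is a least squares loss with rational data. Its Hessian is $H=P+\kappa(I-P)$, so $I\preceq H\preceq\kappa I$.

In case (i) of the lemma, $\loss(\one_S)-\loss(0)\leq-(1-\kappa\zeta)\frac{s'}2$, as required. In case (ii), let $x$ have support $S$ with $|S|\leq(1-\gamma)\kappa s'$. Then $\inner\one x=\inner{\one_S}x$, and $H^{-1}\preceq\frac1\kappa I+P$, so
\[\loss(x)-\loss(0)\geq-\frac12\one_S^\top H^{-1}\one_S\geq-\frac12\Big(\frac{|S|}\kappa+\norm{P\one_S}^2\Big)\geq-(1-\gamma+\zeta)\frac{s'}2 .\]

For matrices, apply $\loss$ to the diagonal of the argument $W$, and add $\frac\kappa2$ times the sum of the squared off-diagonal entries. Case (i) is witnessed by a diagonal matrix. In case (ii), let $\Gamma$ project onto the column space of $W$, so that $\tr W=\inner\Gamma W$. The same calculation gives the lower bound $-\frac12\big(\rank(W)/\kappa+\norm{P\diag(\Gamma)}^2\big)$. The vector $\diag(\Gamma)$ has entries in $[0,1]$ summing to $\rank(W)$, so it is a convex combination of indicators of sets of that size. Hence $\norm{P\diag(\Gamma)}^2\leq\zeta k$ whenever $\rank(W)\leq\kappa s'$.
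\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subspace}]
We use the following theorem of \citet{hastad2001}. Consider a list of equations $\sigma_{i_1}\sigma_{i_2}\sigma_{i_3}=b$ in variables $\sigma_1,\dots,\sigma_n\in\{\pm1\}$, each with three distinct variables and with $b\in\{\pm1\}$. For every fixed $\xi>0$, it is NP-hard to distinguish lists where some assignment satisfies a fraction at least $1-\xi$ of the equations (YES) from lists where none satisfies more than $\frac12+\xi$ (NO).

We include each equation in all six orders. For a uniformly random equation $(i_1,i_2,i_3,b)$, the trilinear form $T(G_1,G_2,G_3)=\E[b\,G_1(i_1)G_2(i_2)G_3(i_3)]$ is then symmetric. In the NO case, $|T(G,G,G)|\leq2\xi$ for all $\pm1$-valued $G$, as we may replace $G$ by $-G$. Independent rounding extends this to all $G$ with $\norm G_\infty\leq1$. By polarization,
\begin{equation}\label{eqn:trilinear}
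|T(G_1,G_2,G_3)|\leq9\xi\,\norm{G_1}_\infty\norm{G_2}_\infty\norm{G_3}_\infty .
\end{equation}

{\em Construction.} Let $m$ be a large power of two, depending only on $D$ and $\zeta$. Set $R_j=m^{4j}$ for $j=1,\dots,m$, write $R=R_m=2^\ell$, and take $\xi=1/(50mR^4)$. Identify the positions $1,2,3$ in an equation with the nonzero elements of $\Ftwo^2$, and let position $0$ hold a dummy symbol $*$.

Let $\Pi$ be the set of the $R^2$ linear maps $\pi:\Ftwo^\ell\to\Ftwo^2$. Let $C=(C_\pi)_{\pi\in\Pi}$ be any tuple of equations. For $u\in\Ftwo^\ell$, define
\[v_u(C)=\big(\text{the index in position $\pi(u)$ of $C_\pi$}\big)_{\pi\in\Pi},\qquad b_u(C)=\prod_{\pi:\,\pi(u)=3}b(C_\pi),\]
where $b(C_\pi)$ is the right-hand side of $C_\pi$.

A {\em block} is a triple consisting of a tuple $C$, a chain of subspaces $L_1\subset\dots\subset L_m=\Ftwo^\ell$ with $|L_i|=R_i$, and a scale $j\in\{1,\dots,m\}$. Let $k$ be the number of blocks. A block has one coordinate for each of the $R_j$ characters $a:L_j\to\{\pm1\}$. For each real function $F$ on $\{*,1,\dots,n\}^\Pi$, define a vector $z$ whose entries in this block are
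\[z(a)=\frac1{R_j-1}\sum_{u\in L_j\setminus\{0\}}a(u)\,b_u(C)\,F(v_u(C)).\]
These vectors form a subspace, and we let $P$ be the orthogonal projection onto it. Since $R$ is a constant, $P$ is a rational matrix computable in polynomial time. By orthogonality of characters,
\begin{equation}\label{eqn:parseval}
\sum_az(a)^2=\frac{R_j}{R_j-1}Q_j,\quad\text{where }Q_j=\frac1{R_j-1}\sum_{u\in L_j\setminus\{0\}}F(v_u(C))^2 .
\end{equation}

{\em YES case.} Given a good assignment $\sigma$, set $\sigma_*=1$ and $F(v)=\prod_\pi\sigma_{v_\pi}$. If $\sigma$ satisfies an equation, then $(1,\sigma_{i_1},\sigma_{i_2},b\sigma_{i_3})$ is a character of $\Ftwo^2$. So if $\sigma$ satisfies every equation in $C$, the map $u\mapsto b_u(C)F(v_u(C))$ is a character of $\Ftwo^\ell$, and $z$ equals $1$ at its restriction to $L_j$. This happens in all but a fraction $R^2\xi$ of the blocks. Let $S$ contain this coordinate in each such block, and an arbitrary coordinate in each other block. Since $|z(a)|\leq1$ and $Q_j=1$ always,
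\[\norm{(I-P)\one_S}^2\leq\norm{\one_S-z}^2\leq k\Big(\frac1{R_1-1}+4R^2\xi\Big),\]
which is at most $\zeta k$ for large $m$.

{\em NO case.} Let $|S|\leq Dk$, and let $z\neq0$ be in the subspace. Draw $C$ and the chain independently and uniformly at random. By symmetry, $\E[Q_1\mid C,L_i,\dots,L_m]=Q_i$. In particular $\E Q_j$ does not depend on $j$, and we rescale $z$ so that it equals $1$. Then $\norm z^2\geq k$ by \eqref{eqn:parseval}. We bound $\inner z{\one_S}$ by splitting the blocks into three classes.

First, consider the blocks with $Q_j>mR_j$. In such a block, $\sum_a|z(a)|\leq\sqrt{2R_jQ_j}\leq\sqrt{2/m}\,Q_j$. Their total contribution is at most $k\sqrt{2/m}$.

Second, let $\mathcal A_j$ be the event that $R_j/m<Q_j\leq mR_j$. By Markov's inequality, $\mathbb P(\mathcal A_j)\leq m/R_j$. So for $i<j$,
\[\E[Q_1\one_{\mathcal A_i}\one_{\mathcal A_j}]=\E[Q_i\one_{\mathcal A_i}\one_{\mathcal A_j}]\leq mR_i\cdot\frac m{R_j}\leq m^{-2}.\]
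Since $\sum_j\one_{\mathcal A_j}\leq1+\sum_{i<j}\one_{\mathcal A_i}\one_{\mathcal A_j}$, we obtain
\[\sum_j\E[Q_j\one_{\mathcal A_j}]=\sum_j\E[Q_1\one_{\mathcal A_j}]\leq2 .\]
The blocks in this class therefore have total squared norm at most $4k/m$. By Cauchy--Schwarz, they contribute at most $2k\sqrt{D/m}$.

Third, consider the blocks with $Q_j\leq R_j/m$. On these blocks the weight $W=\exp(-mQ_j/R_j)$ is at least $1/\mathrm e$. In every block,
\begin{equation}\label{eqn:fourth}
\sum_az(a)^4=\frac{R_j}{(R_j-1)^4}\sum_{\substack{u_1,\dots,u_4\in L_j\setminus\{0\}\\u_1+u_2+u_3+u_4=0}}\ \prod_{r=1}^4b_{u_r}(C)F(v_{u_r}(C)).
\end{equation}
The quadruples made of two equal pairs contribute at most $12Q_j^2/R_j$. After multiplying by $W$, this is at most $12Q_j/(\mathrm em)$.

In every other quadruple the $u_r$ are distinct, so $u_1,u_2,u_3$ are linearly independent. Fix the chain and such a quadruple. Choose $\pi\in\Pi$ sending $u_1,u_2,u_3,u_4$ to positions $1,2,0,3$, and condition on all equations of $C$ except $C_\pi=(i_1,i_2,i_3,b)$. Then $\prod_rb_{u_r}(C)$ is $b$ times a fixed sign, and each $v_u(C)$ depends on at most one of $i_1,i_2,i_3$. Moreover, $W$ is a product over $u\in L_j\setminus\{0\}$ of factors that depend only on $v_u(C)$ and are at most $\exp(-F(v_u(C))^2/R_j^2)$. Note that $|t|\exp(-t^2/R_j^2)\leq R_j$ for all $t$. Hence $W$ times the product in \eqref{eqn:fourth} has the form $b\,G_1(i_1)G_2(i_2)G_3(i_3)$, with $\prod_r\norm{G_r}_\infty\leq R^4$. By \eqref{eqn:trilinear}, its expectation is at most $9\xi R^4$.

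There are at most $(R_j-1)^3$ such quadruples. Since $\sum_az(a)^4\geq0$, it follows that
\[\E\Big[\one\{Q_j\leq R_j/m\}\sum_az(a)^4\Big]\leq\mathrm e\cdot\E\Big[W\sum_az(a)^4\Big]\leq\frac{12}m+18\mathrm e\,\xi R^4\leq\frac{13}m .\]
By H\"older's inequality, the third class contributes at most $(Dk)^{3/4}(13k/m)^{1/4}$.

Adding the three bounds, for large $m$ we have $\inner z{\one_S}\leq\sqrt\zeta\,k\leq\sqrt{\zeta k}\,\norm z$. This holds for every $z$ in the subspace, and so $\norm{P\one_S}^2\leq\zeta k$.
\end{proof}

\end{document}
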